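\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}

\begin{document}
\title[Taylor-Couette flow]{The sharp transition threshold for\\ 2D Taylor-Couette flows in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the transition threshold of the two-dimensional Taylor-Couette flow $(Ar+\frac Br)e_\theta$ in an annulus with Navier boundary conditions. Vorticity perturbations of size $c_0\nu^{1/3}|B|^{2/3}$ in $H^1$ undergo enhanced dissipation at the rate $\nu^{1/3}|B|^{2/3}$. This lowers the exponent $\frac12$ of An, He and Li to $\frac13$. We then prove that $\frac13$ cannot be lowered in any Sobolev space. For fixed $B$ and any $s$ and $\delta>0$, there is a perturbation of size $\nu^{1/3-\delta}$ in $H^s$ whose non-radial velocity is still larger than $\nu^{1/3+\delta}$ at a time $t\ge\nu^{-1/3-\kappa}$, where $\kappa=\kappa(s,\delta)>0$. The construction uses a finite chain of echoes to create a long-lived radial ripple, which then sustains a second train of echoes.
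\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

A laminar flow that is linearly stable for every viscosity $\nu>0$ may tolerate only disturbances that shrink with $\nu$. For two-dimensional shear flows with Navier boundary conditions and Sobolev perturbations, the critical size is expected to be $\nu^{1/3}$. We prove both halves of this statement for the Taylor-Couette (TC) flow.

\subsection{Taylor-Couette flow}
Fix $R>1$ and let $\mathcal D=\{1<r<R\}$. The TC flow $(Ar+\frac Br)e_\theta$ is a steady solution of the Navier-Stokes equations with constant vorticity $2A$. As in \cite{AHL}, the vorticity perturbation $w$ and its stream function $\vp$ solve
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tw-\nu\Delta w+\Big(A+\frac B{r^2}\Big)\pa_\theta w+\{\vp,w\}=0,\\
&\Delta\vp=w,\qquad w|_{r=1,R}=\vp|_{r=1,R}=0,
\end{aligned}\right.
\end{equation}
where $\{\vp,w\}=\frac1r(\pa_r\vp\,\pa_\theta w-\pa_\theta\vp\,\pa_rw)$. The velocity perturbation is $u=\nabla^\perp\vp$. We write $\bar w$ for the angular mean, $w_{\ne}=w-\bar w$, and $u_{\ne}=\nabla^\perp\vp_{\ne}$.

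\subsection{Hydrodynamic stability at high Reynolds number}
Given a norm $X$, the transition threshold is the smallest exponent $\beta$ such that perturbations of size $\nu^\beta$ in $X$ retain the decay of the linearized equation; see \cite{BGM}.

For the plane Couette flow on $\mathbb T\times\mathbb R$, one has $\beta=0$ in suitable Gevrey classes \cite{BMV}. In Sobolev spaces the bound $\beta\le\frac12$ of \cite{BVW} was improved to $\beta\le\frac13$ by Masmoudi and Zhao \cite{MZ} and by Wei and Zhang \cite{WZ1}. In a channel with Navier conditions, $\beta\le\frac12$ was proved in \cite{CLWZ}. Wei and Zhang \cite{WZ2} obtained $\beta\le\frac13$ there for vorticity in $H^3$, and \cite{CLM} treats the infinite channel. For the TC flow, An, He and Li \cite{AHL} proved enhanced dissipation for perturbations of size $\nu^{1/2}|B|^{1/2}R^{-2}$. The same size appears in the recent work \cite{LWW} on TC flows with buoyancy.

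Less is known about lower bounds. Li, Masmoudi and Zhao \cite{LMZ} showed that $\frac12$ is optimal for the Couette flow in $H^1_xL^2_y$. In smoother spaces, the optimality of $\frac13$ is supported by heuristics on echoes \cite{MZ,Kn}, but we know of no proof. Nonlinear echo chains were constructed by Bedrossian \cite{Bed} for the Vlasov-Poisson equation and by Deng and Masmoudi \cite{DM} for the Euler equations. The recent preprint \cite{ZZ} concerns echoes and the sharp Sobolev threshold for the Vlasov-Poisson-Landau equation.

\subsection{Main theorems}
Our first result is stability at the size $\nu^{1/3}$ with one derivative.

\begin{theorem}\label{T1}
There are $c_0,c,C>0$, depending only on $R$, with the following property. Let $0<\nu\le|B|$ and let $w(0)\in H^1_0(\mathcal D)$ satisfy
\[
E(0):=\|w(0)\|_{H^1}\le c_0\nu^{\frac13}|B|^{\frac23}.
\]
Then the solution of \eqref{NS} satisfies $\|\bar w(t)\|_{L^2}\le E(0)$ and
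\begin{align}
\|w_{\ne}(t)\|_{L^2}&\le Ce^{-c\nu^{1/3}|B|^{2/3}t}E(0),\label{ED}\\
\|u_{\ne}(t)\|_{L^2}&\le C\Big(\frac1{1+|B|t}+\Big(\frac\nu{|B|}\Big)^{\frac15}\Big)e^{-c\nu^{1/3}|B|^{2/3}t}E(0)\label{ID}
\end{align}
for all $t\ge0$.
\end{theorem}

Our second result shows that no finite amount of regularity allows a smaller exponent.

\begin{theorem}\label{T2}
Let $s\ge1$ and $0<\delta<\frac1{10}$. There are $\kappa,\nu_0>0$, depending only on $R,s,\delta$, with the following property. If $\tilde\nu:=\nu/|B|\le\nu_0$, then there are $w(0)\in C_c^\infty(\mathcal D)$ and a time $t$ such that the solution of \eqref{NS} satisfies
\[
\|w(0)\|_{H^s}\le|B|\tilde\nu^{\frac13-\delta},\qquad |B|t\ge\tilde\nu^{-\frac13-\kappa},\qquad\|u_{\ne}(t)\|_{L^2}\ge|B|\tilde\nu^{\frac13+\delta}.
\]
\end{theorem}

We have $\|u_{\ne}\|_{L^2}\lesssim\|w_{\ne}\|_{L^2}$, and the right sides of \eqref{ED} and \eqref{ID} are smaller than every power of $\tilde\nu$ at such a time. So these solutions violate both estimates, whatever the constants.

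\begin{corollary}
Fix $R>1$, $B\ne0$ and $s\ge1$. Consider the exponents $\beta$ for which \eqref{ED} holds, with constants independent of $\nu$ and for all small $\nu$, whenever $w(0)\in H^s\cap H^1_0$ and $\|w(0)\|_{H^s}\le\nu^\beta$. Their infimum is exactly $\frac13$.
\end{corollary}

\begin{remark}
The theorem of \cite{AHL} tracks the dependence on $R$, and its norm involves only the radial derivative. We fix $R$ and use the full $H^1$ norm. Theorem \ref{T2} applies to their norm as well. Instability here means the failure of \eqref{ED} and \eqref{ID}; every solution of \eqref{NS} still decays on the time scale $\nu^{-1}$.
\end{remark}

\subsection{Difficulties, new ingredients and the sketch of the proof}

\subsubsection{Stability with one derivative}
We follow the quasi-linear scheme of \cite{WZ2}. We subtract an explicit approximate solution, use an energy estimate up to time $\nu^{-1/6}$, and use space-time estimates afterwards. Lemma \ref{corr} is a damped form of the transport estimate used in that scheme; see \cite[Lemma 2.1]{CLM}. Two points allow $H^1$ data and variable coefficients. The radial part of the data is absorbed into the coordinate, and the frequency parameter in Lemma \ref{corr} is left free.

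\subsubsection{From an echo chain to a radial ripple}
Above the threshold, a smooth wave with angular wave number $m$ amplifies a wave of radial frequency $\eta$ by a factor $\la\gg1$ at each echo. Each echo lowers the angular wave number by $m$. We start from a tiny wave in the mode $Km$, so that the chain ends in the radial mode. It leaves a ripple of frequency $\eta\ll\nu^{-1/3}$, which outlives the enhanced dissipation time. Taking $m$ much larger than $\la$ keeps the nonlinear effects small. They are controlled in an analytic norm with decreasing radius, as in \cite{MV,BM}. Part of the loss of radius depends on the solution, a device of Chemin \cite{Ch}.

\subsubsection{A neutral train of echoes}
A ripple with a steep enough slope changes the linear dynamics, as do the shear flows in \cite{LZ,LMZ}. A second, weaker chain delivers a wave in a low mode $k_0$. Each echo of this wave off the ripple produces a new one. All the relevant Fourier transforms are nonnegative, so we can tune the ripple to make the gain per echo equal to one. The wave then survives well beyond the time $\nu^{-1/3}$.

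\section{\textbf{Derivation of the perturbative equation}}

A rotating frame changes $A$ at will, and a reflection changes the sign of $B$. The substitution $w(t)=|B|\tilde w(|B|t)$ replaces $\nu$ by $\nu/|B|$. We may therefore take $B=-1$. Solutions are global, and
\[
\tfrac12\tfrac d{dt}\|w\|_{L^2}^2+\nu\|\nabla w\|_{L^2}^2=0 .
\]
This gives the bound on $\bar w$, and it proves Theorem \ref{T1} when $\nu$ is bounded below. From now on $\nu$ is small. In Sections 2--4, implicit constants depend only on $R$.

Let $\eps\le c_0\nu^{1/3}$, and let $b\in H^2\cap H^1_0$ be radial with
\begin{equation}\label{b}
\|b\|_{H^1}\lesssim\eps,\qquad\|\Delta b\|_{L^2}\lesssim\nu^{-\frac13}\eps .
\end{equation}
Then $\|b\|_{C^1}\lesssim\nu^{1/6}$. So the angular velocity $\Omega(r)=A-r^{-2}+r^{-1}\pa_r\Delta^{-1}b$ satisfies $\Omega'\approx1$ and $|\Omega''|\lesssim1$. In the coordinates $x=\theta$, $y=\Omega(r)\in I$, we have
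\[
\Delta=J^{-1}\pa_yQ\pa_y+r^{-2}\pa_x^2,\qquad\{\vp,f\}=J^{-1}(\pa_y\vp\,\pa_xf-\pa_x\vp\,\pa_yf).
\]
Here $J=r/\Omega'$ and $Q=r\Omega'$ are bounded below and bounded in $C^1$, and the area element is $J\,dxdy$.

A subscript $k$ denotes a Fourier mode in $x$. A prime on a mode denotes $\pa_y$, and a hat denotes the Fourier transform in $y$ of the extension by zero. We set
\[
\|f\|_{H^1_\mu}=\|f'\|_{L^2}+|\mu|\|f\|_{L^2},\qquad\ga_k=\nu^{\frac13}|k|^{\frac23}+\nu k^2 .
\]
We often use $\ga_k\ge\nu^{1/2}|k|$, $\ga_k^3\ge\nu k^2$ and $\|f\|_{L^\infty}\lesssim|k|^{-1/2}\|f\|_{H^1_k}$.

\section{\textbf{Space-time estimates for the linearized equation}}

In this section, time norms are taken over an interval $[t_*,T]\subset[0,\infty)$, and modes vanish on $\pa I$.

\begin{lemma}\label{corr}
Let $l\ne0$, $\mu,\ga>0$, $\psi\in L^2H^1_0$ and $M=(|l|\mu)^{-1/2}\|\psi\|_{L^2H^1_\mu}$. The solution of $(\pa_t+ily+\ga)h=\psi$, $h(t_*)=0$, satisfies
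\begin{gather*}
\big\|\sup_t|\hat h(t,\xi-lt)|\big\|_{L^2_\xi}+\ga^{\frac12}\|h\|_{L^2L^2}\lesssim M,\\
\|h'\|_{L^2L^2}\lesssim\big(\ga^{-1}(|l|\mu)^{\frac12}+|l|\ga^{-\frac32}\big)M .
\end{gather*}
\end{lemma}
\begin{proof}
We have $\hat h(t,\xi-lt)=\int_{t_*}^te^{-\ga(t-\tau)}\hat\psi(\tau,\xi-l\tau)d\tau$. By Cauchy-Schwarz,
\[
|\hat h(t,\xi-lt)|^2\le\frac\pi{|l|\mu}\int_{t_*}^te^{-2\ga(t-\tau)}\big(\mu^2+(\xi-l\tau)^2\big)|\hat\psi(\tau,\xi-l\tau)|^2d\tau .
\]
This gives the first line. The function $h'$ solves the same equation with source $\psi'-ilh$, which gives the second.
\end{proof}

Fix a small $c_1\in(0,\frac14)$, to be specified in Lemma \ref{app}, and let $0<c\le c_1$ be small. Put $\cE_k=e^{c\nu^{1/3}t}$ for $k\ne0$ and $\cE_0=1$. Define
\begin{align*}
\|f\|_{X_k}={}&\|\cE_kf\|_{L^\infty L^2}+\nu^{\frac12}\|\cE_kf'\|_{L^2L^2}\\
&+\ga_k^{\frac12}\|\cE_kf\|_{L^2L^2}+|k|\|\cE_k\Delta_k^{-1}f\|_{L^2H^1_k}.
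\end{align*}

\begin{proposition}\label{lin}
Let $(\pa_t+iky-\nu\Delta_k)f=F_1+F_2+J^{-1}F_3'$, with $F_2=0$ if $k=0$. Then
\[
\|f\|_{X_k}\lesssim\|\cE_kf(t_*)\|_{L^2}+\|\cE_kF_1\|_{L^1L^2}+\ga_k^{-\frac12}\|\cE_kF_2\|_{L^2L^2}+\nu^{-\frac12}\|\cE_kF_3\|_{L^2L^2}.
\]
\end{proposition}
\begin{proof}
The weight adds a source $c\nu^{1/3}\cE_kf$ of type $F_2$, which is absorbed when $c$ is small. So we take $\cE_k=1$. Let $N$ be the right side, and set
\[
E=\|f\|_{L^\infty L^2}+\nu^{\frac12}\|f\|_{L^2H^1_k},\qquad G=\ga_k^{\frac12}\|f\|_{L^2L^2}.
\]
The energy estimate in $L^2(Jdy)$ gives $E^2\lesssim N^2+NG$, which settles the case $k=0$.

Let $k\ne0$, $0<\vartheta<1$ and $\nu|k|\mu\le\ga_k^2$. Given $\psi$, take $h$ from Lemma \ref{corr} with $l=k$ and $\ga=\vartheta\ga_k$. Then
\[
\int\langle f,\psi\rangle dt=\langle f,h\rangle(T)-\int\langle(\pa_t+iky)f,h\rangle dt+\ga\int\langle f,h\rangle dt .
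\]
We insert the equation and integrate by parts in $y$. This gives
\begin{equation}\label{dual}
\Big|\int\langle f,\psi\rangle dt\Big|\le\big(C_\vartheta(E+N)+C\vartheta^{\frac12}G\big)M .
\end{equation}

If $\nu k^2\ge1$, then $G\lesssim E$. Otherwise take $\mu=(\ga_k/\nu)^{1/2}$ and $\psi=(1-\mu^{-2}\pa_y^2)^{-1}f$, with Dirichlet conditions. Then $\|f-\psi\|_{L^2}\le\mu^{-1}\|f'\|_{L^2}$ and $M\lesssim\ga_k^{-1/2}\|f\|_{L^2L^2}$. So \eqref{dual} gives $G\le C_\vartheta(E+N)+C\vartheta^{1/2}G$. Fixing $\vartheta$ small, we get $E+G\lesssim N$ in both cases.

Finally take $\mu=|k|$ and $\psi=J\vp$, where $\vp=\Delta_k^{-1}f$. Then \eqref{dual} gives $\|\vp\|_{L^2H^1_k}^2\lesssim N|k|^{-1}\|\vp\|_{L^2H^1_k}$.
\end{proof}

The next estimate handles sources that oscillate like a sheared wave.

\begin{proposition}\label{mod}
Let $l,n\ne0$, $k=l+n$ and $0<\mu\le|l|+|n|+\nu^{-1/3}$. If $(\pa_t+iky-\nu\Delta_k)f=e^{-inyt}\psi$ and $f(t_*)=0$, with $\psi\in L^2H^1_0$, then
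\[
\|f\|_{X_k}\lesssim M:=(|l|\mu)^{-\frac12}\|e^{2c_1\ga_nt}\psi\|_{L^2H^1_\mu}.
\]
\end{proposition}
\begin{proof}
Let $\ga=\ga_l+\ga_n$, so that $\ga^3\ge\nu l^2$, $\ga^2\gtrsim\nu|l|\mu$ and $\ga\gtrsim\ga_k$. Take $h$ from Lemma \ref{corr} and set $g=e^{-inyt}h$. The lemma applies to $e^{2c_1\ga_nt}h$ with damping $\ga-2c_1\ga_n\ge\ga/2$. Moreover $\nu^{1/2}|n|t\lesssim\ga_n^{1/2}e^{c_1\ga_nt}$ and $\hat g(t,\xi-kt)=\hat h(t,\xi-lt)$. Hence
\[
\big\|\sup_t\cE_k|\hat g(t,\xi-kt)|\big\|_{L^2_\xi}+\ga^{\frac12}\|e^{2c_1\ga_nt}g\|_{L^2L^2}+\nu^{\frac12}\|\cE_kg'\|_{L^2L^2}\lesssim M .
\]
For $k\ne0$ we have $\int k^2(k^2+(\xi-kt)^2)^{-1}dt=\pi$. With \eqref{A2}, this gives $\|g\|_{X_k}\lesssim M$.

The difference $f-g$ has source $(\ga-\nu k^2r^{-2})g+\nu J^{-1}(Qg')'$. The second term is of type $F_3$. If $|l|\ge2|n|$, then $\ga\approx\ga_k$ and the first term is of type $F_2$. Otherwise $\ga\approx\ga_n$, and Cauchy-Schwarz in time shows that it is of type $F_1$. Each has size $O(M)$, so Proposition \ref{lin} applies.
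\end{proof}

\section{\textbf{Nonlinear stability}}

Let $p\in H^1_0$ have zero angular mean and $\|p\|_{H^1}\le\eps$. Put $\alpha_n=\|p_n\|_{H^1_n}$, so that $\|\alpha\|_{\ell^2}\lesssim\eps$. Define
\[
w^L_n=e^{-inyt}a_n,\qquad a_n=e^{-\Phi_n}p_n,\qquad\Phi_n=\nu n^2\Big(\frac{Qt^3}{3J}+\frac t{r^2}\Big),
\]
and let $\vp^L=\Delta^{-1}w^L$. We write $\nabla_n=(\pa_y,in)$.

\begin{lemma}\label{app}
If $c_1$ is small, then
\begin{align}
\|a_n\|_{H^1_n}+|n|^{\frac32}\langle t\rangle\|\nabla_n\vp^L_n\|_{L^\infty}&\lesssim e^{-4c_1\ga_nt}\alpha_n,\label{L1}\\
\|e^{c_1\ga_nt}\,tn\vp^L_n\|_{L^2(0,\infty;L^\infty)}&\lesssim|n|^{-\frac32}\alpha_n.\label{L2}
\end{align}
The residual $\mathcal R=(\pa_t+y\pa_x-\nu\Delta)w^L$ is given by
\begin{equation}\label{res}
\mathcal R_n=i\nu ntJ^{-1}e^{-inyt}(Qa_n)'-\nu J^{-1}(e^{-inyt}Qa_n')'.
\end{equation}
\end{lemma}
\begin{proof}
Formula \eqref{res} is a direct computation. We have $\Phi_n\approx\nu n^2(t^3+t)\gtrsim\ga_nt-1$. A $y$-derivative does not increase the size of $\Phi_n$ or of $\pa_t\Phi_n$. For small $c_1$ it follows that
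\[
\int_0^\infty\|\pa_te^{4c_1\ga_nt-\Phi_n}\|_{C^1}dt\lesssim1 .
\]
This gives the bound on $a_n$. It also shows that $S(\xi)=\sup_te^{4c_1\ga_nt}|\widehat{Ja_n}(t,\xi)|$ satisfies
\[
\|(|n|+|\xi|)S\|_{L^2}\lesssim\alpha_n,\qquad\|S\|_{L^1}\lesssim|n|^{-\frac12}\alpha_n .
\]
By \eqref{A3},
\begin{align*}
e^{4c_1\ga_nt}|\nabla_n\vp^L_n|&\lesssim\int\frac{S\,d\xi}{|n|+|\xi-nt|},\\
e^{4c_1\ga_nt}|\vp^L_n|&\lesssim\int\frac{S\,d\xi}{n^2+(\xi-nt)^2}.
\end{align*}
Now use $|n|t\le|\xi|+|\xi-nt|$. Cauchy-Schwarz in the first integral gives \eqref{L1}. Young's inequality in the second gives \eqref{L2}.
\end{proof}

\begin{proposition}\label{step}
Let $c_0$ be small and $T=\nu^{-2/5}$. Let $w(0)=b+p+q$, with $b$ as in \eqref{b}, and put $e=w-b-w^L$. The following hold on $[0,T]$.
\begin{enumerate}
\item[(i)] If $\|q\|_{L^2}\lesssim\nu^{1/3}\eps$, then $\|\bar e\|_{L^2}+e^{c\nu^{1/3}t}\|e_{\ne}\|_{L^2}\le\nu^{1/5}\eps$.
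\item[(ii)] If $p=0$ and $\|q\|_{L^2}\le3\nu^{1/5}\eps$, then $\|w_{\ne}(t)\|_{L^2}\lesssim e^{-c\nu^{1/3}t}\|w_{\ne}(0)\|_{L^2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\vp^e=\Delta^{-1}e$ and $\mathsf L=|\log\nu|^{1/2}$. The error solves
\begin{equation}\label{e}
(\pa_t+y\pa_x-\nu\Delta)e=-\{\vp^L+\vp^e,e\}-\{\vp^L+\vp^e,b+w^L\}+\nu\Delta b-\mathcal R .
\end{equation}
We take $t_*=\nu^{-1/6}$ in case (i) and $t_*=0$ in case (ii).

\smallskip
\emph{Step 1: the interval $[0,t_*]$ in case (i).} The first bracket drops out of the $L^2$ energy estimate. Summing \eqref{A1} over the modes gives $\|\nabla\vp^e\|_{L^\infty}\lesssim\mathsf L\|e\|_{L^2}+\nu\|\nabla e\|_{L^2}$. Also $\|\nabla(b+w^L)\|_{L^2}\lesssim\eps\langle t\rangle$. So the Gronwall factor is at most $\exp(C\mathsf L\eps t_*^2)\le e^{C\mathsf L}$. By Lemma \ref{app},
\begin{align*}
\int_0^{t_*}\|\{\vp^L,b+w^L\}\|_{L^2}dt&\lesssim\eps\int_0^{t_*}\big(\langle t\rangle\|\pa_x\vp^L\|_{L^\infty}+\|\pa_y\vp^L\|_{L^\infty}\big)dt\\
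&\lesssim\eps^2t_*^{\frac12}\le\nu^{\frac14}\eps .
\end{align*}
The first term of \eqref{res} is $O(\nu^{1/2}\eps)$ in $L^2$, and the second is $O(\nu\eps)$ in $H^{-1}$. These terms, $\nu\Delta b$ and $q$ contribute $O(\nu^{1/3}\eps)$. Hence
\begin{equation}\label{early}
\sup_{t\le t_*}\|e\|_{L^2}\lesssim e^{C\mathsf L}\nu^{\frac14}\eps\le\nu^{\frac7{30}}\eps .
\end{equation}

On $[t_*,T]$ put $X_k=\|e_k\|_{X_k}$ and $X=\|X_k\|_{\ell^2}$. We estimate the contribution of each term of \eqref{e} to $X_k$. Throughout $k=l+n$, so that $\cE_k\le\cE_l\cE_n$.

\smallskip
\emph{Step 2: transport of $e$.} Let $\vp$ be $\vp^L$ or $\vp^e$. The interaction of the modes $l$ and $n$ is
\[
J^{-1}\big(ik\vp_l'e_n-(il\vp_le_n)'\big).
\]
We treat these two terms as $F_2$ and $F_3$. Note that $|k|\ga_k^{-1/2}$ is bounded both by $\nu^{-1/2}$ and by $C\nu^{-1/2}(\ga_l^{1/2}+\ga_n^{1/2})$. So the contribution is $O(\nu^{-1/2}s_lX_n)$, where
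\begin{multline*}
s_l=\|\cE_ll\vp_l\|_{L^2L^\infty}\\
+\min\Big\{\|\cE_l\vp_l'\|_{L^2L^\infty},\ \|\cE_l\vp_l'\|_{L^\infty L^\infty}+\ga_l^{\frac12}\|\cE_l\vp_l'\|_{L^2L^\infty}\Big\}.
\end{multline*}
For $\vp^L$, Lemma \ref{app} gives $\sum s_l\lesssim\eps/t_*$. For $\vp^e$, the definition of $X_l$ and \eqref{A1} give $s_l\lesssim\langle l\rangle^{-1/2}X_l$. For $l\ne0$ they also give
\begin{equation}\label{field}
s_l\lesssim\|\cE_l\nabla_l\vp^e_l\|_{L^2L^\infty}\lesssim|l|^{-\frac12}\ga_l^{-\frac12}X_l .
\end{equation}
We use the first bound for $|l|\le\nu^{-1/2}$ and \eqref{field} for the other modes. This gives $\sum s_l\lesssim\mathsf LX$. The total contribution to $X$ is $O((\nu^{-1/3}\eps+\nu^{-1/2}\mathsf LX)X)$.

\smallskip
\emph{Step 3: the terms without a factor $t$.} The interaction of $\vp_l$ with $b$ is $-J^{-1}il\vp_lb'$. Its interaction with $w^L_n$ is
\[
J^{-1}e^{-inyt}(in\vp_l'a_n-il\vp_la_n')+e^{-inyt}\psi,\qquad\psi=-J^{-1}lnt\,\vp_la_n .
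\]
We postpone $\psi$. For $\vp^L$, the other terms are of type $F_1$, and by \eqref{L1} their total size is $O(\mathsf L^2\eps^2)$.

For $\vp^e$, the term with $b$ is of type $F_2$, of size $O(\nu^{-1/3}\eps X_l)$. The term with $a_n$ is of type $F_1$. By \eqref{field}, its size is $O(\nu^{-1/3}|l|^{-5/6}X_l\alpha_n)$ for $l\ne0$. For $l=0$ it is $O(\ga_n^{-1}X_0\alpha_n)$. The total is $O(\nu^{-1/3}\eps X)$.

\smallskip
\emph{Step 4: the term $\psi$.} For $\vp^e$, apply Proposition \ref{mod} with $\mu=|l|+|n|$. Since
\[
\|\vp_la_n\|_{H^1_\mu}\lesssim\min(|l|,|n|)^{-\frac12}\|\vp_l\|_{H^1_l}\|a_n\|_{H^1_n},
\]
the contribution is at most
\[
C|n|^{\frac12}\ga_n^{-1}\|\vp^e_l\|_{L^2H^1_l}\alpha_n\lesssim\nu^{-\frac13}|l|^{-1}X_l\alpha_n .
\]
The total is again $O(\nu^{-1/3}\eps X)$.

For $\vp^L$ and $|n|>\nu^{-1/5}$, treat the term as $F_1$. By \eqref{L2}, its size is $O(\ga_n^{-1/2}|l|^{-3/2}\alpha_l\alpha_n)$, and here $\ga_n^{-1/2}\le\nu^{-1/10}$. For $|n|\le\nu^{-1/5}$, Lemma \ref{app} gives
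\begin{align*}
\|e^{2c_1\ga_nt}\psi\|_{L^2L^2}&\lesssim|l|^{-\frac32}\alpha_l\alpha_n,\\
\|e^{2c_1\ga_nt}\psi'\|_{L^2L^2}&\lesssim(\ga_n^{-\frac12}+|n|)|l|^{-\frac12}\alpha_l\alpha_n .
\end{align*}
Proposition \ref{mod} with $\mu=\nu^{-1/5}$ then bounds the contribution by $C\nu^{-1/10}|l|^{-1}\alpha_l\alpha_n$. The total is $O(\nu^{-1/10}\eps^2)=O(\nu^{7/30}\eps)$.

\smallskip
\emph{Step 5: conclusion.} The two terms of \eqref{res} are of types $F_1$ and $F_3$, and they contribute $O(\nu^{1/3}\eps)$. The term $\nu\Delta b$ contributes $O(\nu^{2/3}T\eps)=O(\nu^{4/15}\eps)$. Therefore
\[
X\lesssim\|e(t_*)\|_{L^2}+\nu^{\frac7{30}}\eps+(c_0+\nu^{-\frac12}\mathsf LX)X .
\]
The same holds on every shorter interval. Since $\nu^{1/5}\eps\le\nu^{1/2+1/30}$, a continuity argument gives $X\lesssim\|e(t_*)\|_{L^2}+\nu^{7/30}\eps$. With \eqref{early}, this proves (i).

In case (ii), each term in the equation for a nonzero mode contains a nonzero mode of $e$. Steps 2 and 3 give
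\[
X_{\ne}\lesssim\|e_{\ne}(0)\|_{L^2}+(c_0+\nu^{-\frac12}\mathsf LX)X_{\ne},\qquad X_{\ne}=\|(X_k)_{k\ne0}\|_{\ell^2}.
\]
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\eps=E(0)$. Apply Proposition \ref{step}(i) with $p=w_{\ne}(0)$ and $b=e^{\nu^{2/3}\Delta}\bar w(0)$, where $\Delta$ has Dirichlet conditions. With \eqref{L1}, this proves \eqref{ED} and \eqref{ID} on $[0,T]$. It also gives
\[
\|\bar w(T)-e^{\nu T\Delta}\bar w(0)\|_{L^2}\le\tfrac32\nu^{\frac15}\eps .
\]
Since $\nu^{1/3}T=\nu^{-1/15}$, any fixed constant times $e^{-c\nu^{1/3}T}$ is at most $e^{-c\nu^{1/3}T/2}$.

We show by induction on $j\ge1$ that $\|w_{\ne}(jT)\|_{L^2}\le\eps e^{-c\nu^{1/3}jT/2}$, and that $\|w_{\ne}\|_{L^2}\le C\eps e^{-c\nu^{1/3}t/2}$ on $[0,jT]$. Assume this for some $j$. The mean solves the heat equation with source $-r^{-1}\pa_r(r\,\overline{u^rw_{\ne}})$. By \eqref{A1}, $\|\overline{u^rw_{\ne}}\|_{L^2}\lesssim\|w_{\ne}\|_{L^2}^2$. So the effect of this source on $[T,jT]$ is at most
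\[
C\nu^{-\frac12}\big\|\|w_{\ne}\|_{L^2}^2\big\|_{L^2(T,jT)}\le\nu\eps,
\]
uniformly in $j$. Hence Proposition \ref{step}(ii) applies at time $jT$, with $b=e^{\nu jT\Delta}\bar w(0)$. This completes the induction and proves \eqref{ED}. For $t\ge T$, estimate \eqref{ID} follows from \eqref{ED} after reducing $c$.
\end{proof}

\section{\textbf{Analytic estimates in a thin layer}}

We turn to Theorem \ref{T2}. After a dilation and a change of time scale, the annulus is $R^{-1/2}<r<R^{1/2}$ and $A=-B=\frac12$. This changes $\nu$ and the norms only by factors depending on $R$ and $s$. Put
\[
x=\theta,\qquad y=\tfrac12(1-r^{-2}),\qquad\varrho=1-2y .
\]
With $(u^1,u^2)=\varrho^2(\pa_y\vp,-\pa_x\vp)$, system \eqref{NS} becomes
\begin{equation}\label{true}
\pa_tw+(y+u^1)\pa_xw+u^2\pa_yw=\nu(\varrho^3\pa_y^2-2\varrho^2\pa_y+\varrho\pa_x^2)w .
\end{equation}
Our solution will live in a thin layer around $y=0$. We first construct it for a model on $\mathbb T\times\mathbb R$ that agrees with \eqref{true} in the layer.

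\subsection{Parameters}
Let $\kappa_0=\delta/(10^5s)$ and set
\begin{gather*}
\la=\nu^{-\kappa_0},\qquad K=\lceil s/\kappa_0\rceil,\qquad k_0=\lceil\log^2\nu\rceil,\qquad\eta=\nu^{-\frac13}/\la,\qquad\fa=\la/\eta,\\
m\in k_0\mathbb N\cap[\la^{120},2\la^{120}],\qquad Z=m^2,\qquad H=m^{-10},\qquad D=m^{20},\\
t_0=10D,\qquad t_1=\eta/m,\qquad L=\la^2m^{\frac13},\qquad T_1=Lt_1,\qquad T_2=\la^{\frac54}\eta .
\end{gather*}
Here $H$ is the width of the layer, and $D$ is the width of the frequency windows. Note that
\[
\nu\eta^3=\la^{-3},\qquad\nu m^2T_1^3=\la^3,\qquad L^2/m\le\la^{-36},\qquad T_1\ll\eta/k_0,\qquad D\le\nu^{-0.003}.
\]
Implicit constants may now depend on $R,s,\delta$. For small $\nu$ they are, like $k_0$, smaller than any fixed positive power of $\la$. All functions will have angular wave numbers in $k_0\mathbb Z$. A quantity is \emph{negligible} if it is $O(\exp(-\nu^{-1/2}))$.

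\subsection{The model}
We write the velocity of \eqref{true} as
\[
u^1_k(y)=\int P^1_k(y,\varsigma)w_k(y-\varsigma)d\varsigma,\qquad u^2_k(y)=-ik\int P_k(y,\varsigma)w_k(y-\varsigma)d\varsigma .
\]
By Lemma \ref{kernel}, for small $\varsigma\ne0$ both kernels are analytic in $y$ in a fixed complex disc. Let $P^0_k(\varsigma)=-\frac1{2|k|}e^{-|k||\varsigma|}$ be the kernel of the plane Couette flow.

Let $\chi_0\in C_c^\infty(-3,3)$ be even, with values in $[0,1]$ and equal to $1$ on $[-2,2]$. Let $\Gamma$ be the centred Gaussian density with standard deviation $\nu^{3/10}$, and put
\[
Y=\Gamma*\big(y\chi_0(y/H)\big),\qquad\Xi_k(z,\varsigma)=\chi_0(\varsigma/H)\big(P_k(z,\varsigma)-P^0_k(\varsigma)\big).
\]
The difference $Y-y$ is negligible on $|y|\le H$. The model is
\begin{equation}\label{model}
\pa_tw+(y+U^1)\pa_xw+U^2\pa_yw=\nu\tilde\Delta w\qquad\text{on }\mathbb T\times\mathbb R .
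\end{equation}
The operator $\tilde\Delta$ is obtained from the right side of \eqref{true} by replacing $\varrho$ with $1-2Y$. The velocity $U$ is obtained by replacing $P^1_k(y,\varsigma)$ with $\chi_0(\varsigma/H)P^1_k(Y(y),\varsigma)$, and $P_k(y,\varsigma)$ with $P^0_k(\varsigma)+\Xi_k(Y(y),\varsigma)$.

From now on a hat denotes the Fourier transform in the sheared frame:
\[
f(t,x,y)=\sum_k\int\hat f(t,k,\xi)e^{ikx+i(\xi-kt)y}d\xi .
\]
Products become convolutions, and $\pa_t+y\pa_x$ becomes $\pa_t$. The flat Laplacian $\Delta_0$ becomes $-(k^2+(\xi-kt)^2)$. We say that $(k,\xi)$ is \emph{resonant} at time $t$ if $k\ne0$ and $|\xi-kt|\le D$. The resonant part of $U^2$ is defined by
\[
\widehat{V[w]}=i\operatorname{sgn}(k)\,\Theta(k,\xi-kt)\,\hat w,\qquad\Theta(k,\xi)=\frac{|k|\mathbf 1_{|\xi|\le D}}{k^2+\xi^2},\qquad\Theta(0,\xi)=0 .
\]
Note that $\int\Theta(k,\xi-kt)dt\le\pi/|k|$. With $W=U^2-V[w]$, equation \eqref{model} reads
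\begin{equation}\label{model2}
\begin{gathered}
(\pa_t+y\pa_x-\nu\Delta_0)w+V[w]\pa_yw=\cN,\\
\cN=\nu(\tilde\Delta-\Delta_0)w-W\pa_yw-U^1\pa_xw .
\end{gathered}
\end{equation}

\subsection{Weighted norms}
We work on an interval $[t_a,T]\subset[t_0,T_2]$, with the weights
\[
E_t(k,\xi)=\mathsf z(k)\exp\Big(\sigma|k|+\rho(t)|\xi|-\ell(t)(|\xi|+T|k|)\Big).
\]
Here $\sigma>0$, and $\rho$ is nonincreasing with values in $(0,2/\eta]$. The factor $\mathsf z\ge1$ satisfies $\mathsf z(k+l)\le\mathsf z(k)\mathsf z(l)$. Put
\[
\|f\|_t=\sum_k\int E_t|\hat f|\,d\xi,\qquad[f]=\sum_k\int\sup_t\big(E_t|\hat f|\big)d\xi .
\]
The loss $\ell$ is defined by $\ell(t_a)=0$ and
\[
\dot\ell=8\|V[w]\|_t+8H^{-\frac12}\big(\|W\|_t+T^{-1}\|U^1\|_t\big).
\]
All estimates below are made on an interval $[t_a,t']$, with $t'\le T$, on which
\begin{equation}\label{adm}
\ell\le\tfrac14\min\{\rho(T),\sigma/T\}.
\end{equation}
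On this interval $\|fg\|_t\le\|f\|_t\|g\|_t$. Time integrals and suprema refer to it, and $\ell$ without an argument means $\ell(t')$.

\begin{lemma}\label{curv}
We have $\|U^1\|_t\lesssim H\|w\|_t$, $\|U^2\|_t\lesssim\|w\|_t$ and
\[
\int\|W\|_tdt\lesssim H[w],\qquad\nu\|(\tilde\Delta-\Delta_0)w\|_t\lesssim H\nu\|\Delta_0w\|_t+HT^{-1}\|w\|_t .
\]
\end{lemma}
\begin{proof}
Let $\mathbb A$ be the algebra of functions of $y$ with norm $\int e^{2|\xi|/\eta}|\hat f|d\xi$, with the constants adjoined. Its elements act boundedly on $\|\cdot\|_t$. Since $\eta^{-1}\le\nu^{3/10}$, we have $\|Y\|_{\mathbb A}\le C_0H$. The last estimate follows from this, from $|\xi|\le H\xi^2+H^{-1}$, and from $\nu T\le H^2$.

Apply Cauchy's formula on the circle $|z|=2C_0H$, where $\|z(z-Y)^{-1}\|_{\mathbb A}\le2$. It reduces the velocity estimates to the convolution kernels $\chi_0(\varsigma/H)P_k^1(z,\varsigma)$ and $\Xi_k(z,\varsigma)$ with $z$ fixed. The first has $L^1$ norm $O(H)$. For the second, Lemma \ref{kernel} and $|k|\ge k_0$ give
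\[
|\Xi_k|+\frac{|\pa_\varsigma\Xi_k|}{|k|+H^{-1}}\lesssim\frac H{|k|}e^{-|k||\varsigma|/2}\mathbf 1_{|\varsigma|\le3H}.
\]
Thus $|k|\|\Xi_k\|_{L^1}\lesssim1$, and the Fourier transform of $\Xi_k$ has $L^1$ norm at most
\[
C\|\Xi_k\|_{L^2}^{\frac12}\|\pa_\varsigma\Xi_k\|_{L^2}^{\frac12}\lesssim H/|k| .
\]
The corresponding symbol in $W$ is $k$ times this transform, evaluated at $\xi-kt$. So its time integral is $O(H)$. The non-resonant part of the flat symbol has time integral at most $2/D$.
\end{proof}

By Lemma \ref{curv}, the usual contraction argument solves \eqref{model} locally in any fixed weight of this type, with $\int\|\Delta_0w\|\,dt<\infty$. The existence time depends only on $\nu$ and on the norm of the data. Hence $w$ and $\ell$ can be continued as long as \eqref{adm} is strict and $\|w\|_t$ stays bounded.

Write $w=b+v$, where $(\pa_t+y\pa_x-\nu\Delta_0)b=0$ and $V[b]=0$. Put $\beta=\sup_t\|(|\xi|+T|k|)b\|_t$, where symbols act as Fourier multipliers.

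\begin{lemma}\label{energy}
Suppose $\|v(t_a)\|_{t_a}+\|b(t_a)\|_{t_a}+\ell\beta\le\la^2m\fa$. Then
\begin{gather*}
[v]\lesssim\|v(t_a)\|_{t_a}+\ell\beta+m^{-3}\fa,\qquad\int\|\cN\|_tdt\le m^{-3}\fa,\\
\ell\le8\int\|V[v]\|_tdt+m^{-3}\fa .
\end{gather*}
\end{lemma}
\begin{proof}
Let
\[
\mathcal F=[v]+\int\big(\dot\ell\,\|(|\xi|+T|k|)v\|_t+\nu\|\Delta_0v\|_t\big)dt .
\]
Integrating \eqref{model2} at each $(k,\xi)$ gives
\[
\mathcal F\le2\|v(t_a)\|_{t_a}+2\int\big(\|V[v]\pa_yb\|_t+\|V[v]\pa_yv\|_t+\|\cN\|_t\big)dt .
\]
Since $|\xi-kt|\le|\xi|+T|k|$, the first two terms in the integral contribute at most $\ell\beta/8$ and $\mathcal F/8$. Both $[b]$ and $\nu\int\|\Delta_0b\|_tdt$ are at most $\|b(t_a)\|_{t_a}$. So the definition of $\ell$ and Lemma \ref{curv} give
\[
\int\|\cN\|_tdt+\Big(\ell-8\int\|V[v]\|_tdt\Big)\lesssim H^{\frac12}\big(\mathcal F+\ell\beta+\|b(t_a)\|_{t_a}\big).
\]
We absorb $\mathcal F$ and use $H^{1/2}\la^2m\ll m^{-3}$.
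\end{proof}

To estimate the resonant velocity, take a time weight $0<\omega\le1$ and put
\[
\cW(\tau,k,\xi)=\int_\tau^{t'}\omega(t)E_t(k,\xi)\Theta(k,\xi-kt)\,dt .
\]
Given a background $b^0$, define $\mathcal Lf=(\pa_t+y\pa_x-\nu\Delta_0)f+V[f]\pa_yb^0$. We say that $b^0$ has \emph{gain at most $1-\vartheta$} if, whenever $(l,\xi')$ is resonant at time $\tau$,
\begin{equation}\label{gain}
\sum_j\int\cW(\tau,l+j,\xi'+\zeta)\,|\widehat{\pa_yb^0}(\tau,j,\zeta)|\,d\zeta\le(1-\vartheta)\,\omega(\tau)E_\tau(l,\xi').
\end{equation}

\begin{lemma}\label{volt}
Assume \eqref{gain}. If $\mathcal Lf=F-V[v]\pa_yv$, then
\[
\vartheta\int\omega\|V[f]\|_tdt\lesssim\|f(t_a)\|_{t_a}+\int\|F\|_tdt+\ell\,[v]\sup_t\big(t\omega(t)\big).
\]
If $\mathcal Lf=F$, the same holds without the last term.
\end{lemma}
\begin{proof}
By Duhamel's formula,
\[
|\hat f(t)|\le|\hat f(t_a)|+\int_{t_a}^t\Big(|\widehat{V[f]\pa_yb^0}|+|\hat F|+|\widehat{V[v]\pa_yv}|\Big)d\tau .
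\]
Multiply by $\omega E_t\Theta$ and integrate in $t,k,\xi$. Each source is then integrated against $\cW$. By \eqref{gain}, the first source gives at most $(1-\vartheta)\int\omega\|V[f]\|_tdt$. For the data and for $F$ we use $\cW(\tau)\le\pi E_\tau$.

In the last source, $V[v]$ is resonant at time $\tau$. So the symbol of the derivative on $v$ is at most $|\xi-k\tau|+D$, where $(k,\xi)$ is the output frequency. If the output is resonant at a time $t\ge\tau$, this is at most $|k|(t-\tau)+2D\le3|k|t$. Hence
\[
(|\xi-k\tau|+D)\,\cW(\tau,k,\xi)\le3\pi E_\tau(k,\xi)\sup_t\big(t\omega(t)\big).
\]
The product estimate and $\int\|V[v]\|_tdt\le\ell$ finish the proof.
\end{proof}

\section{\textbf{Nonlinear instability}}

\subsection{The echo chain}
Let $g(y)=g_*(Dy)$, where $g_*$ is a fixed even Schwartz function with $g_*(0)=1$ whose Fourier transform is nonnegative and supported in $[-1,1]$. Define $b$ and $v^L$ at time $t_0$ by
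\begin{gather*}
\hat b(\pm m,\xi)=m\fa\,\hat g(\xi),\\
\hat v^L(\pm Km,\xi)=a\hat g(\xi\mp\eta),\qquad\hat v^L(\pm(Km+k_0),\xi)=Z^{-1}a\hat g(\xi\mp\eta),
\end{gather*}
with all other modes zero. The amplitude $a>0$ is chosen below. Let $b$ evolve by $(\pa_t+y\pa_x-\nu\Delta_0)b=0$. Since $t_0=10D$, we have $V[b]=0$. Let $v^L$ solve $\mathcal Lv^L=0$ with $b^0=b$.

On $[t_0,T_1]$ we use $T=T_1$ and
\[
e^{\sigma m}=C_*\la,\qquad\rho(t)=\frac{1+(1+t/t_1)^{-1/2}}\eta,\qquad\omega(t)=\frac{t_1}{t_1+t}.
\]
Here $C_*$ is a large absolute constant. We take $\mathsf z(k)=1$ if $m\mid k$, and $\mathsf z(k)=Z$ otherwise. The bootstrap assumption is
\begin{equation}\label{boot}
\ell\le2\fa/m .
\end{equation}
It gives $\ell\eta\ll1$ and $\ell mT_1\le2\la L/m\ll1$, and hence \eqref{adm}.

\begin{lemma}\label{chain}
One can choose $a\approx k_0\eta^{-1}\la^{-K}$ so that the following hold.
\begin{enumerate}
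\item[(i)] $\|v^L(t_0)\|_{t_0}\le\fa/2$ and $8\int\|V[v^L]\|_tdt\le\fa/m$.
\item[(ii)] The part of $v^L(T_1)$ with $|k|<m/2$ is $F_0+2\operatorname{Re}F_1$, where $F_0$ is radial and $F_1$ lies in the mode $k_0$. The transforms $\hat F_0$ and $\hat F_1$ are nonnegative, and are supported within $(K+1)D$ of $\pm\eta$ and of $\eta$ respectively. Moreover $\hat F_0$ is even, and
\begin{equation}\label{tune}
\pi\int_0^\infty\xi\hat F_0\,d\xi=k_0,\qquad\int\hat F_1\,d\xi\approx k_0\fd,\qquad\fd:=\frac1{Z\eta}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
A wave $f$ in a mode $l>0$ acts on the mode $j$ of $b^0$ and produces, in the mode $l+j$, the source
\begin{equation}\label{source}
\int\Theta(l,\xi'-l\tau)\,\hat f(\tau,l,\xi')\,(\xi-\xi'-j\tau)\,\hat b^0(\tau,j,\xi-\xi')\,d\xi' .
\end{equation}
Suppose that $\hat f\ge0$ is supported in $|\xi'-\eta|\lesssim D$, and that $m\le l\le Km+k_0$. The source is active only for $\tau=(\eta+O(D))/l$.

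The wave produced in the mode $l+m$ has $\xi-(l+m)t<-D$ from then on, so it is never resonant. The wave produced in the mode $l-m$ is nonnegative, and its support is wider by at most $D$ on each side. It is complete before it becomes resonant. Up to that time, or up to $T_1$ if that is earlier, all viscous factors are $1-O(\la^{-3})$. So the mass $\int\hat f\,d\xi$ is multiplied by
\[
(1+o(1))\,\frac\pi l\cdot\frac{m\eta}l\cdot m\fa=(1+o(1))\,\pi\la\,\frac{m^2}{l^2}\approx\la .
\]
After $K$ steps the two chains reach the modes $0$ and $k_0$. Neither is resonant before $T_1$. The negative modes are the complex conjugates. This proves (ii), with $a$ defined by the first identity in \eqref{tune}.

The wave of the chain in the mode $jm$ has mass $\approx k_0\eta^{-1}\la^{-j}$ and weight $O(\la^j)$. In the mode $jm+k_0$, the factor $Z^{-1}$ in the mass cancels $\mathsf z$. Since $\int\Theta\,dt\le\pi/m$ for these modes, (i) follows.
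\end{proof}

\begin{lemma}\label{gain1}
Under \eqref{boot}, $b$ has gain at most $\frac12$.
\end{lemma}
\begin{proof}
Let $(l,\xi')$ be resonant at time $\tau$. Let $(k,\xi)=(l+j,\xi'+\zeta)$ be resonant at a time $t\ge\tau$, where $j=\pm m$ and $|\zeta|\le D$. Then $|k(t-\tau)+j\tau|\le3D$. As $\tau\ge10D$, the signs of $k$ and $j$ are opposite, and
\[
|l|=|k|+m,\qquad\frac{m\tau}2\le|k|(t-\tau)\le2m\tau,\qquad|\xi|\ge\frac{m\tau t}{4(t-\tau)} .
\]
Put $X=1+\tau/t_1$. From the definition of $\rho$,
\[
\rho(\tau)-\rho(t)\ge\frac{X^{-1/2}(t-\tau)}{2\eta(t_1+t)},\qquad\text{so}\qquad(\rho(\tau)-\rho(t))|\xi|\ge\frac{(X-1)^2}{8X^{3/2}} .
\]
With absolute constants $C$, it follows that
\begin{gather*}
\frac{E_t(k,\xi)}{E_\tau(l,\xi')}\le\frac C{C_*\la}\exp\Big(-\frac{(X-1)^2}{8X^{3/2}}\Big),\\
\frac{m\tau}{|k|}\,\frac{\omega(t)}{\omega(\tau)}\le2(t-\tau)\frac{t_1+\tau}{t_1+t}\le2t_1X .
\end{gather*}
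Also $\int|\widehat{\pa_yb}(\tau,j,\zeta)|d\zeta\le2m\fa\cdot m\tau$ and $m\fa t_1=\la$. So the gain is at most
\[
CC_*^{-1}\sup_{X\ge1}X\exp\Big(-\frac{(X-1)^2}{8X^{3/2}}\Big),
\]
which is at most $\frac12$ for large $C_*$.
\end{proof}

We now solve \eqref{model} with the localized data
\begin{equation}\label{data}
w(t_0)=\chi\cdot(b+v^L)(t_0),\qquad\chi=\Gamma*\chi_0(20\,\cdot/H).
\end{equation}
We claim that $\|(1-\chi)g\|_{\mathbb A}$ is smaller than any power of $H$. For $|\xi|\le2D$, this holds because $1-\chi$ is negligible on $|y|\le H/20$, while $g$ decays rapidly on the scale $D^{-1}=H^2$. For $|\xi|>2D$ it follows from the decay of $\hat\chi$. Hence $v^e=w-b-v^L$ satisfies $\|v^e(t_0)\|_{t_0}\le m^{-4}\fa$.

Let $\|\cdot\|''$ be the norm with weight $\exp(|k|/m+|\xi|/(2\eta))$.

\begin{proposition}\label{stage1}
The solution exists on $[t_0,T_1]$ and satisfies \eqref{boot}, $[w]\le\la^2m\fa$, and
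\[
\|\bar w(T_1)-F_0\|''\le\la^{-30}\fa,\qquad\|w_{\ne}(T_1)-2\operatorname{Re}F_1\|''\le\la^{-29}\fd .
\]
\end{proposition}
\begin{proof}
Assume \eqref{boot}. We have $\|b(t_0)\|_{t_0}\lesssim\la m\fa$ and $\beta\lesssim\la m\fa\cdot mT_1=\la^2mL$. So Lemma \ref{energy} applies and gives $[v]\lesssim\la^2L\fa$. Since $\mathcal Lv^e=\cN-V[v]\pa_yv$, Lemmas \ref{volt} and \ref{gain1} give
\begin{equation}\label{Ve}
\int\omega\|V[v^e]\|_tdt\lesssim m^{-3}\fa+t_1\ell[v]\lesssim\la^3Lm^{-2}\fa .
\end{equation}
As $\omega\gtrsim1/L$, we get $\int\|V[v^e]\|_tdt\lesssim\la^{-33}\fa/m$. By Lemmas \ref{energy} and \ref{chain}, $\ell\le\frac32\fa/m$. This closes the bootstrap.

Let $\|\cdot\|'$ be the norm $\|\cdot\|''$ with the extra factor $\mathsf z$. The weight $E_t$ exceeds the weight of $\|\cdot\|'$ by at least the factor $\exp(|k|/m+|\xi|/(4\eta))$. This has two consequences. First,
\begin{equation}\label{nl}
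\int\|V[v]\|'\,\|\pa_yv\|'\,dt\lesssim\ell\,(\eta+mT_1)[v]\lesssim\la^3L^2m^{-1}\fa\le\la^{-33}\fa .
\end{equation}
Second, a resonant frequency with $|l|\ge m/2$ has $|\xi|\ge mt/4$. So for any $f$,
\begin{equation}\label{late}
\|V[f]_{|l|\ge m/2}\|'\le e^{-t/(16t_1)}\|V[f]\|_t .
\end{equation}
We apply Duhamel's formula for $\pa_t+y\pa_x-\nu\Delta_0$, with the sources
\[
-V[v^L]\pa_yb,\qquad-V[v^e]\pa_yb,\qquad-V[v]\pa_yv,\qquad\cN .
\]

\emph{Modes $|k|<m/2$.} The data vanish, and the first source produces $F_0+2\operatorname{Re}F_1$. Only modes $|l|>m/2$ of $V[v^e]$ enter the second source. Since $\|\pa_yb\|'\lesssim\la mt/t_1$, estimates \eqref{Ve} and \eqref{late} bound its contribution by
\[
C\la m\int\omega\|V[v^e]\|_tdt\lesssim\la^4Lm^{-1}\fa\le\la^{-33}\fa .
\]
The other two sources are bounded by \eqref{nl} and Lemma \ref{energy}.

\emph{Modes $|k|\ge m/2$.} We have $\int_\tau^{T_1}(\xi-kt)^2dt\ge k^2(T_1-\tau)^3/12$. So the data, and all sources acting before $T_1/2$, are damped by $e^{-c\la^3}$. After $T_1/2$, the background $b$ itself carries such a factor. Only $V[v]\pa_yv$ and $\cN$ on $[T_1/2,T_1]$ remain, and they are bounded as before.

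Altogether $\|w(T_1)-F_0-2\operatorname{Re}F_1\|'\lesssim\la^{-33}\fa$. This is enough for $k=0$. It is also enough for $m\nmid k$, where $\mathsf z=Z$ and $\fa/Z=\la\fd$.

It remains to treat $k\in m\mathbb Z\setminus\{0\}$. Consider an interaction in $V[v]\pa_yv$ at a time $t\ge T_1/2$. If the mode of $V[v]$ is a multiple of $m$, then \eqref{late} gains $e^{-L/32}$. Otherwise neither factor is in a multiple of $m$, and we gain $Z^{-2}$ in \eqref{nl}. So these modes have norm $O(m^{-3}\fa)=O(\la\fd/m)$.
\end{proof}

\subsection{The neutral echo train}
On $[T_1,T_2]$ we restart the estimates, with $\ell(T_1)=0$, $T=T_2$ and
\[
\mathsf z=1,\qquad\sigma=\frac1m,\qquad\rho=\frac1{k_0T_2},\qquad\omega(t)=e^{-6t/T_2}.
\]
Let $N=k_0T_2/\eta=k_0\la^{5/4}$. Let $b^0$ and $b^1$ be the flat heat evolutions of $F_0$ and of $\bar w(T_1)-F_0$. Put $b=b^0+b^1$ and $v=w-b$. Let $v^L$ now solve $\mathcal Lv^L=0$ with $v^L(T_1)=2\operatorname{Re}F_1$, and put $v^e=v-v^L$.

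\begin{proposition}\label{stage2}
The solution exists on $[T_1,T_2]$, with $\ell\le\la^2\fd$ and $[v]\lesssim\la^3\fd$. There is a time $t_\sharp\in[T_2/4,T_2]$ at which
\begin{equation}\label{lower}
\int_{|\xi-k_0t_\sharp|\le D}|\hat w(t_\sharp,k_0,\xi)|\,d\xi\gtrsim\fd D^{-2}.
\end{equation}
\end{proposition}
\begin{proof}
Assume $\ell\le\la^2\fd$. Then $\ell T_2\le\la^4/Z\ll1/m$, so \eqref{adm} holds.

\emph{The gain.} Let $(k,\xi')$ be resonant at time $\tau$, and let $(k,\xi'+\zeta)$ be resonant at a time $t\ge\tau$, with $\zeta$ in the support of $\hat F_0$. Then $|k(t-\tau)-\zeta|\le2D$. So $\zeta$ has the sign of $k$, and $|k|(t-\tau)\ge\eta/2$. Since $|\zeta|\le2\eta$ and $\rho\eta=1/N$, the identity in \eqref{tune} bounds the gain of $b^0$ by
\[
\frac{k_0}{|k|}\exp\Big(\frac2N-\frac{3k_0}{|k|N}\Big)\le1-\frac1{2N}.
\]
This holds because either $|k|=k_0$ or $|k|\ge2k_0$.

\emph{The error.} Proposition \ref{stage1} gives $\|\pa_yb^1\|_t\lesssim\la^{-29}$, and hence $\beta\lesssim k_0$. So Lemma \ref{energy} gives $[v]\lesssim\la^3\fd$. We apply Lemma \ref{volt}, with $\vartheta=1/(2N)$, to $v^L$ and to
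\[
\mathcal Lv^e=\cN-V[v]\pa_yb^1-V[v]\pa_yv .
\]
This gives $\int\|V[v^L]\|_tdt\lesssim Nk_0\fd$ and
\begin{equation}\label{Ve2}
\int\|V[v^e]\|_tdt\lesssim N\big(\la^{-29}\fd+m^{-3}\fa+\la^{-29}\ell+T_2\ell[v]\big)\le\la^{-25}\fd .
\end{equation}
By Lemma \ref{energy}, $\ell\le\frac12\la^2\fd$. This closes the bootstrap.

\emph{The main term.} We use \eqref{source} with $l=k_0$ and $j=0$. The part of $\hat b^0$ near $-\eta$ produces waves that are never resonant. The part near $\eta$ produces a sequence of nonnegative waves $F_1,F_2,\dots$. The wave $\hat F_i$ is supported within $i(K+1)D$ of $i\eta$. It is complete before it becomes resonant, which happens in an interval of length at most $D^2$ around $i\eta/k_0$.

We compare the masses of consecutive waves. We have
\[
\int\Theta(k_0,\xi-k_0t)\,dt=\frac\pi{k_0}\big(1-O(k_0/D)\big).
\]
Viscosity multiplies each wave, between its creation and the end of its resonance, by $1-O(\nu\eta^3)$. It multiplies $\hat b^0$ by $1-O(\nu\eta^2T_2)=1-O(\la^{-7/4})$. By \eqref{tune}, the ratio of consecutive masses is therefore $1-O(\la^{-7/4})$. Since $N\la^{-7/4}\to0$, the wave with $i=\lfloor N/2\rfloor$ still has mass $\approx k_0\fd$.

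On its resonance interval $I_i\subset[T_2/4,T_2]$, we thus have
\[
\int_{I_i}\int|\widehat{V[v^L]}(t,k_0,\xi)|\,d\xi\,dt\gtrsim\fd .
\]
By \eqref{Ve2}, the same holds for $V[w]$. Since $\Theta\le1$ and $|I_i|\le D^2$, this gives \eqref{lower}.
\end{proof}

\subsection{Return to the annulus}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $w$ be the solution of the model on $[t_0,T_2]$. By Propositions \ref{stage1} and \ref{stage2},
\[
\|\nabla w\|_{L^\infty}\le m^2,\qquad\int_{t_0}^{T_2}\|U^2\|_{L^\infty}dt\ll H .
\]
Each higher derivative of $w$ is bounded by a power of $\nu^{-1}$.

\emph{Localization.} Let $\alpha=\nu^{-0.55}$. For large $C$, the functions
\[
\Psi_\pm=\exp\Big(-\alpha\Big(\pm y-\frac H4-\int_{t_0}^t\|U^2\|_{L^\infty}d\tau\Big)+C\nu\alpha^2t\Big)
\]
are supersolutions of the transport-diffusion equation \eqref{model}. They dominate $|w|$ at time $t_0$, by the Gaussian decay of $\chi$. Since $\nu\alpha T_2\ll H$, the maximum principle gives $|w|\le e^{-\alpha|y|/3}$ for $|y|\ge H/2$. By interpolation, every fixed Sobolev norm of $w$ on $|y|\ge0.6H$ is negligible.

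\emph{Comparison.} Let $\tilde w=\chi_0(3y/H)w$. It is supported in $|y|\le H$, so it is a smooth function on the annulus. For $|y|,|y-\varsigma|\le H$, the kernels and coefficients of the model differ from those of \eqref{true} only through the negligible quantity $Y-y$. Hence $\tilde w$ solves \eqref{true} up to a negligible error in $L^2$.

Let $w^*$ be the exact solution with $w^*(t_0)=\tilde w(t_0)$. The energy estimate gives
\[
\frac d{dt}\|w^*-\tilde w\|_{L^2}\lesssim\|\nabla\tilde w\|_{L^\infty}\|w^*-\tilde w\|_{L^2}+e^{-\nu^{-1/2}} .
\]
Since $m^2T_2\le\nu^{-0.35}$, the difference is smaller than any power of $\nu$ on $[t_0,T_2]$.

\emph{Size of the data.} In \eqref{data}, the term $b$ has amplitude $O(m\fa)$, and each derivative costs $O(m^{21})$. The term $v^L$ has amplitude $O(\fa\la^{-K})$, and each derivative costs $O(\eta)$. Since $\la^K\ge\eta^s$ and $\fa=\la^2\nu^{1/3}$,
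\[
\|w^*(t_0)\|_{H^s}\lesssim m^{21s+1}\fa\le\nu^{\frac13-\frac\delta2}.
\]

\emph{Size at time $t_\sharp$.} By \eqref{lower} and Cauchy-Schwarz, $\|w_{k_0}(t_\sharp)\|_{H^{-1}(\mathbb R)}\gtrsim\fd D^{-7/2}$. The same holds for $\tilde w$. As $\tilde w$ is supported away from the boundary, this norm is at most $Ck_0$ times the $L^2$ norm of the $k_0$-th mode of its velocity. Therefore the velocity $u^*$ of $w^*$ satisfies
\[
\|u^*_{\ne}(t_\sharp)\|_{L^2}\gtrsim\fd D^{-4}\ge\nu^{\frac13+\frac\delta2}.
\]
Finally $t_\sharp-t_0\gtrsim\nu^{-1/3}\la^{1/4}$. We move the origin of time to $t_0$ and undo the normalizations. The theorem follows with $\kappa=\kappa_0/5$.
\end{proof}

\appendix
\section{Basic Estimates}

Let $\mathsf r=\log r\in(\mathsf r_-,\mathsf r_+)$. The Dirichlet solution of $\Delta_k\vp=f$ is
\[
\vp(r)=\int G_k(\log r,\log\tilde r)f(\tilde r)\,\tilde r\,d\tilde r ,
\]
where
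\begin{equation}\label{G}
G_k=-\frac{\sinh k(\mathsf r_<-\mathsf r_-)\,\sinh k(\mathsf r_+-\mathsf r_>)}{k\sinh k(\mathsf r_+-\mathsf r_-)} .
\end{equation}
Here $\mathsf r_<$ and $\mathsf r_>$ are the smaller and the larger of the two arguments. For $k=0$ we take the limit.

\begin{lemma}
In the coordinates of Section 2, let $\vp=\Delta_k^{-1}f$. Then
\begin{equation}\label{A1}
\|\vp'\|_{L^\infty}+|k|\|\vp\|_{L^\infty}\lesssim\langle k\rangle^{-\frac12}\|f\|_{L^2}.
\end{equation}
For $k\ne0$,
\begin{gather}
\|\vp\|_{H^1_k}^2\lesssim\int\frac{|\hat f|^2}{k^2+\xi^2}\,d\xi,\label{A2}\\
\|\vp\|_{L^\infty}\lesssim\int\frac{|\widehat{Jf}|}{k^2+\xi^2}\,d\xi,\qquad\|\vp'\|_{L^\infty}\lesssim\int\frac{|\widehat{Jf}|}{|k|+|\xi|}\,d\xi .\label{A3}
\end{gather}
\end{lemma}
\begin{proof}
Off the diagonal, the derivatives of $G_k$ of order $j$ are bounded by $C\langle k\rangle^{j-1}e^{-|k||\mathsf r-\tilde{\mathsf r}|}$. Cauchy-Schwarz gives \eqref{A1}. Estimate \eqref{A2} follows from $\|\vp\|_{H^1_k}^2\approx|\langle f,J\vp\rangle|$ and $J\vp\in H^1_0$.

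Now view $G_k$ as a function of the second variable $\tilde y$, extended by zero. Its $L^1$ norm is $O(k^{-2})$, and its second derivative is a measure of bounded mass. The function $\pa_yG_k$ has $L^1$ norm $O(|k|^{-1})$ and bounded total variation. So their Fourier transforms are $O((k^2+\xi^2)^{-1})$ and $O((|k|+|\xi|)^{-1})$. Parseval's identity gives \eqref{A3}.
\end{proof}

\begin{lemma}\label{kernel}
There is $d>0$, depending only on $R$, such that for real $\varsigma$ with $0<|\varsigma|\le d$ the kernels of Section 5 are analytic in $|y|\le d$. There $|P^1_k|\lesssim1$ for all $k$. For $k\ne0$,
\[
P_k(y,\varsigma)=-\frac{\varrho(y)^2}{2|k|\,\varrho(y-\varsigma)^2}\,e^{-|k||\varsigma|\,\mathsf h(y,\varsigma)}+\Pi_k(y,\varsigma).
\]
The functions $\mathsf h$ and $\Pi_k$ are analytic in both variables, $\mathsf h(0,0)=1$, and $|\Pi_k|+|\pa_\varsigma\Pi_k|\lesssim e^{-d|k|}$.
\end{lemma}
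\begin{proof}
In these coordinates $\mathsf r=-\frac12\log\varrho$ and $r\,dr=\varrho^{-2}dy$. So $P_k$ and $P^1_k$ are $G_k$ and $\pa_yG_k$, multiplied by $\varrho(y)^2\varrho(y-\varsigma)^{-2}$. Write $\mathsf r(y)-\mathsf r(y-\varsigma)=\varsigma\,\mathsf h(y,\varsigma)$.

By \eqref{G}, the function $G_k+\frac1{2|k|}e^{-|k||\mathsf r-\tilde{\mathsf r}|}$ is a combination of the exponentials $e^{\pm k\mathsf r\pm k\tilde{\mathsf r}}$. Its coefficients are $O(R^{-|k|})$, because $\mathsf r_\pm=\pm\frac12\log R$. The claims for $k\ne0$ follow for small $d$. For $k=0$, the function $G_0$ is $\frac12|\mathsf r-\tilde{\mathsf r}|$ plus a fixed polynomial.
\end{proof}

\end{document}
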